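\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Algorithm}{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\rmax}{r_{\max}}
\newcommand{\rmin}{r_{\min}}
\newcommand{\mmin}{m_{\min}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ii}{\mathrm{i}}

\title{A Semi-Streaming Algorithm for Maximum (Weighted) Matching\\ in $\Ot(1/\sqrt{\eps})$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

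\begin{document}
\maketitle

\begin{abstract}
We give a semi-streaming algorithm that finds a $(1-\eps)$-approximate maximum weight matching in $\Ot(1/\sqrt{\eps})$ passes, where $\Ot$ hides factors polylogarithmic in the number $n$ of vertices. The best previous bounds were linear in $1/\eps$. The space is $\Ot(n)$ on bipartite graphs, for every $\eps$, and $\Ot(n/\eps^{5/2})$ on general graphs.

The algorithm moves a dual solution in small steps. It uses a matrix entropy regularizer to control the effect of these steps on the edges it has not stored. The method also solves bipartite matching exactly in $\Ot(n)$ space, using $\Ot(\sqrt n)$ passes for polynomially bounded weights and $n^{4/9+o(1)}$ passes for cardinality.
\end{abstract}

\section{Introduction}

In the semi-streaming model~\cite{FKMSZ}, an algorithm reads the edges of an $n$-vertex graph several times, in arbitrary order, with $\Ot(n)$ bits of memory. For $(1-\eps)$-approximation it is customary to allow a further $\poly(1/\eps)$ factor in the memory. We ask how many passes are needed to find a $(1-\eps)$-approximate maximum matching. The known algorithms fall into three groups (see Table~\ref{tab}).

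\begin{itemize}
\item \textbf{Passes independent of $n$.} For cardinality matching, $O(1/\eps^2)$ passes suffice on bipartite graphs~\cite{ALT}. Terao~\cite{Terao} and Chen~\cite{Chen} recently extended this bound to general graphs, and~\cite{Chen} handles weights with an extra factor of $\log(1/\eps)$.
\item \textbf{Passes linear in $1/\eps$.} Ahn and Guha~\cite{AG} and Assadi~\cite{Assadi} use $O(\log(n)/\eps)$ passes on weighted general graphs, and a $\log\log n$ factor can be saved with polylogarithmically more space. For bipartite cardinality matching, \cite{AJJST} achieves $\Ot(1/\eps)$ passes in space independent of $\eps$.
\item \textbf{Exact algorithms.} In $\Ot(n)$ space, bipartite matching can be solved in $n^{2/3+o(1)}$ passes~\cite{HLMT}, and its weighted version in $\Ot(\sqrt{|E|})$ passes~\cite{LSZZZ}. With $\Ot(n^{1.5})$ space, $\Ot(\sqrt n)$ passes suffice~\cite{BSW}.
\end{itemize}

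The lower bounds are only logarithmic in $1/\eps$~\cite{AS,LNNS}. Assadi~\cite{Assadi} asked whether $O(1/\eps)$ passes are enough, and conjectured that the truth may be much smaller still.

\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|c|c|}
\hline
Reference & Space & Passes & Graphs & Objective\\
\hline\hline
\multicolumn{5}{|c|}{$(1-\eps)$-approximation}\\
\hline
\cite{ALT} & $\Ot(n)$ & $O(1/\eps^2)$ & bipartite & size\\
\cite{Terao,Chen} & $\Ot(n/\eps^2)$ & $O(1/\eps^2)$ & general & size\\
\cite{AJJST} & $\Ot(n)$ & $O(\log(n)\log(1/\eps)/\eps)$ & bipartite & size\\
\cite{Assadi} & $\Ot(n/\eps)$ & $O(\log(n)/(\eps\log\log n))$ & general & weight\\
Result~\ref{res:bip} & $\Ot(n)$ & $\Ot(1/\sqrt\eps)$ & bipartite & weight\\
Result~\ref{res:gen} & $\Ot(n/\eps^{5/2})$ & $\Ot(1/\sqrt\eps)$ & general & weight\\
\hline\hline
\multicolumn{5}{|c|}{exact}\\
\hline
\cite{HLMT} & $\Ot(n)$ & $n^{2/3+o(1)}$ & bipartite & size\\
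\cite{LSZZZ} & $\Ot(n)$ & $\Ot(\sqrt{|E|})$ & bipartite & weight\\
\cite{BSW} & $\Ot(n^{1.5})$ & $\Ot(\sqrt n)$ & bipartite & weight\\
Corollary~\ref{cor:weighted} & $\Ot(n)$ & $\Ot(\sqrt n)$ & bipartite & weight\\
Corollary~\ref{cor:card} & $\Ot(n)$ & $n^{4/9+o(1)}$ & bipartite & size\\
\hline
\end{tabular}
\caption{The closest earlier bounds and the bounds of this paper.}\label{tab}
\end{table}

\subsection*{Our Contributions}

We reduce the exponent of $1/\eps$ from $1$ to $1/2$. Throughout, weights are positive integers bounded by $\poly(n)$. We may thus assume $\eps\ge1/\poly(n)$, since smaller values already force an exact answer.

\begin{result}\label{res:bip}
There is a randomized streaming algorithm that, given a weighted bipartite graph and $\eps\in(0,1)$, uses $\Ot(n)$ bits of space and
\[
O\!\left(\frac{\log^3 n\cdot\log^{3/2}(\log(n)/\eps)}{\sqrt\eps}\right)
\]
passes, and outputs a $(1-\eps)$-approximate maximum weight matching with probability $1-e^{-\Omega(n)}$.
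\end{result}

\begin{result}\label{res:gen}
On weighted general graphs, the same guarantee and pass bound hold with $\Ot(n/\eps^{5/2})$ bits of space.
\end{result}

These results improve the pass bounds of~\cite{AG,Assadi} for every $\eps\le1/\log^5n$. For $\eps\le1/\log^7n$ they use $o(1/\eps)$ passes, and polynomially fewer than $1/\eps$, which confirms Assadi's conjecture in that range. The two exact algorithms of Table~\ref{tab} are derived in Section~\ref{sec:ext}.

There are three limitations. We obtain no improvement for constant $\eps$. On general graphs we use more space than~\cite{Assadi}. Finally, we optimize only passes and space, and our small-space implementation uses exhaustive search between passes.

\paragraph{Prior approaches.}
The algorithm of~\cite{Assadi} solves the problem on a sample and then favors the edges violated by the sample's dual solution, much as in Clarkson's method~\cite{Clarkson}. Each pass is only guaranteed to make progress on an $\eps$ fraction of an optimal matching.

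A different source of ideas is the work on interior point methods for unit-capacity flow~\cite{Madry,KLS,AMV}. It gains over the usual iteration count by bounding each step in $\ell_\infty$ as well as in energy, and it suggested our choice of step length. Those methods keep a barrier term for every edge. Lee and Sidford~\cite{LS} reweight such terms so that the iteration count depends on $n$ rather than $|E|$. The difficulty in our setting is to do without most of the terms altogether.

\paragraph{Our approach.}
We maintain a fractional vertex cover and repeat the following, with $\delta\approx\sqrt\eps$.
\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
\begin{enumerate}
\item In one pass, store the edges whose slack is close to a required margin.
\item Move the cover by a $\delta$ fraction, solving a convex program on the stored edges.
\item Repair the cover at the few vertices whose unstored edges may have lost their margin.
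\end{enumerate}
\end{minipage}}
\end{center}
The margins are themselves variables. Each vertex has a unit vector, and an edge needs less margin when the vectors of its endpoints are aligned. We charge for alignment by the negative von Neumann entropy of the Gram matrix, as in matrix multiplicative weights~\cite{AK}.

The key step is to encode the cover in the complex phases of these vectors. Rotating phases preserves entropy, so a rotation can be paid for using the stored edges alone. Yet it affects the inner product across \emph{every} aligned edge, stored or not. This lets us show that only $\Ot(\delta n)$ repairs are needed in all $\Ot(1/\delta)$ passes. Each costs $\Ot(\delta)$, for a total error of $\Ot(\delta^2n)$. Small random perturbations of the margins keep the stored graph sparse, by a union bound over dual solutions in the spirit of~\cite{Assadi}.

\section{Preliminaries}

\paragraph{Notation.}
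The input is a simple graph $G=(V,E)$ with $E\ne\emptyset$. For $H\subseteq E$, we write $\mu(H,w)$ for the maximum $w$-weight of a matching in $H$. For a nonnegative vector $y$, let $|y|$ be the sum of its entries. We use real arithmetic until Section~\ref{sec:precision}.

\subsection{Matching Duality}

An \emph{odd-set cover} of $(H,w)$ consists of numbers $y_v\ge0$ for vertices and $z_S\ge0$ for odd sets $S\subseteq V$, such that $y_u+y_v+\sum_{S\ni u,v}z_S\ge w_{uv}$ for all $uv\in H$. Its value is $|y|+\sum_Sz_S(|S|-1)/2$.

\begin{fact}[\cite{Edmonds,CM}]\label{fact:dual}
For rational weights, the minimum value of an odd-set cover of $(H,w)$ is $\mu(H,w)$. It is attained with $z$ supported on a laminar family, and with $z=0$ if $H$ is bipartite.
\end{fact}

\subsection{Matrices and Sampling}

For positive semidefinite $X$ and positive definite $Y$ of equal trace, let $S(X\|Y)=\tr X(\ln X-\ln Y)$.

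\begin{fact}\label{fact:hell}
$\|\sqrt X-\sqrt Y\|_F^2\le S(X\|Y)$.
\end{fact}
\begin{proof}
For $a\ge0$ and $b>0$ we have $a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. Sum this over the eigenpairs $(a,u)$ of $X$ and $(b,v)$ of $Y$, with weights $|\ip{u,v}|^2$.
\end{proof}

\begin{fact}[\cite{JL}]\label{fact:jl}
For $\poly(n)$ complex unit vectors and $\sigma\in(0,1)$, there is a string of $\poly(\log n,1/\sigma)$ bits per vector from which all inner products can be recovered up to additive error $\sigma$.
\end{fact}

\begin{fact}[{\cite[Lemma 2.3]{BR}}]\label{fact:tail}
Let $k\ge4$ be even and let $X$ be a sum of $k$-wise independent variables in $[0,1]$. Then $\Pr[|X-\Ex X|\ge a]\le8((k\,\Ex X+k^2)/a^2)^{k/2}$ for $a>0$. In particular, $|X-\Ex X|\le\Ex X/2+4k$ with probability at least $1-8\cdot2^{-k}$.
\end{fact}

\subsection{Balancing the Weights}

The error of our main algorithm is proportional to the sum, over all vertices, of the largest incident weight. The next lemma makes this sum comparable to the optimum. Its marking procedure was suggested by the bound of~\cite{AKM} on the number of houses used by Pareto optimal matchings.

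\begin{lemma}\label{lem:balance}
In $O(\log^2n)$ passes and $\Ot(n)$ space, one can deterministically find a set $E_0\subseteq E$, numbers $\ell_v\ge0$, a number $\nu\in[\mu(E,w),2\mu(E,w)]$, and powers of two $U_v\ge\mmin\ge\nu/n$, with the following properties. Put $w'_{uv}=w_{uv}-\ell_u-\ell_v$.
\begin{enumerate}
\item $w'_{uv}\le\min(U_u,U_v)$ for every edge, and $\nu\le\sum_vU_v=O(\nu\log^2n)$.
\item $\mu(H,w)=|\ell|+\mu(H,w')$ whenever $E_0\subseteq H\subseteq E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $a=0\in\IR^V$. Whenever an arriving edge has $a_u+a_v<w_{uv}$, add the deficit to both endpoints. This local ratio pass gives $a_u+a_v\ge w_{uv}$ for all edges and $|a|\le2\mu(E,w)$~\cite{PS}. Set $\nu=|a|$. Let $\tau_0$ be the largest power of two at most $\nu/n$, and set $\mmin=2\tau_0$.

We run the following in parallel for each $\tau=\tau_0,2\tau_0,\dots$, up to the first value above $\nu$. Let $C_\tau=\{v:a_v\ge\tau\}$. Call a vertex \emph{free} if it lies outside $C_\tau$ and has not yet been claimed. There are $q=\lceil\log_2n\rceil+1$ stages.

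In a stage, each $u\in C_\tau$ starts with $t_u=0$. We make one pass for each $j=b-1,\dots,0$, where $2^b=\poly(n)$ exceeds all weights. During this pass, $u$ greedily claims up to two free neighbors along edges of weight at least $t_u+2^j$. If it claims two, it increases $t_u$ by $2^j$. By induction, after this pass all edges from $u$ to free vertices weigh less than $t_u+2^j$. Hence:
\begin{quote}
$(*)$ If $u\in C_\tau$ has a free neighbor $v$ at the end of a stage, then during that stage it claimed two vertices along edges of weight at least $w_{uv}$.
\end{quote}

Let $E_0$ be the set of all claiming edges; there are at most $n$ for each $\tau$. Let $V_\tau$ consist of $C_\tau$ and the claimed vertices, so $|V_\tau|=O(|C_\tau|\log^2n)$. Define
\[
U_v=2\min\{\tau:v\notin V_\tau\},\qquad \ell_u=\max\Big(0,\ \max_{uv\in E}(w_{uv}-U_v)\Big).
\]
Then $U_v>a_v$, and so $\ell_v\le a_v$. Part 1 follows from these definitions, together with $\sum_vU_v\le2\tau_0n+\sum_\tau4\tau|V_\tau|$ and $\sum_\tau\tau|C_\tau|\le2\nu$.

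For part 2, let $M\subseteq H$ be a matching that maximizes
\[
|\ell|+w'(M)=w(M)+\sum_{u\text{ unmatched}}\ell_u .
\]
It suffices to show that every unmatched vertex has $\ell_u=0$. Suppose instead that $u$ is unmatched and $\ell_u=w_{uv}-2\tau>0$, where $v\notin V_\tau$. Then $a_v<\tau$, so $u\in C_\tau$.

By $(*)$, $u$ claimed two vertices in stage $q$ along edges of weight at least $w_{uv}$. If a vertex claimed in stage $k\ge2$ is matched to some $u'\in C_\tau$, then by $(*)$ the vertex $u'$ claimed two vertices in stage $k-1$ along edges at least as heavy as its matching edge. Repeating this grows a binary tree of distinct vertices. Since $2^q>n$, the tree contains a claimed vertex $x$ that is not matched into $C_\tau$.

Flip the alternating path from $u$ to $x$, and discard the old matching edge of $x$ if there is one. We gain at least $w_{uv}$ and lose $\ell_u$. At $x$ we lose either $\ell_x<\tau$ or an edge with both ends outside $C_\tau$, which weighs less than $2\tau$. The net gain is positive, a contradiction.
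\end{proof}

\section{Maximum Weight Bipartite Matching}\label{sec:bip}

This section proves Result~\ref{res:bip}. The definitions and the first four lemmas are set up so that they can be reused for general graphs.

\paragraph{Variables.}
Apply Lemma~\ref{lem:balance}, and from now on ignore edges with $w'_e\le0$. For each vertex $v$ and each power of two $m\in[\mmin,U_v]$, create a \emph{left} and a \emph{right} variable of \emph{mass} $m$. There are $N=O(n\log n)$ variables. Write $m_i$ for the mass of variable $i$, and $\Gamma=\sum_im_i$. Then
\[
\nu\le\Gamma=O(\nu\log^2n),\qquad \Gamma/\mmin=O(n\log^2n).
\]
For an edge $e=uv$ with $u<v$, let $m_e$ be the least power of two that is at least $\max(w'_e,\mmin)$. We identify $e$ with the pair $ij$, where $i$ is the left variable of $u$ and $j$ is the right variable of $v$, both of mass $m_e$. Its \emph{cost} is $c_e=w'_e/m_e\in(0,1]$. For $p\in\IR_{\ge0}^N$, put
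\[
f(p)=\sum_{v\in V}\ \max_{i\text{ a variable of }v}m_ip_i .
\]
If $p_i+p_j\ge c_e$ for all edges, then these maxima form a fractional vertex cover of $(E,w')$.

\paragraph{Parameters.}
Set
\begin{gather*}
\eps_0=\frac{\eps\nu}{42\Gamma},\qquad K=\lceil\log_2(1/\eps_0)\rceil+1,\qquad A=\frac{2K\ln N}{\eps_0},\qquad \Lambda=2A,\\
L=\lceil2\log_2n\rceil,\qquad\gamma=\frac1{8L},\qquad\eta=\frac{\gamma}{1024},\qquad\delta=\sqrt{\frac{\eta^3}{128A}},\qquad\rmax=\frac{\delta}{2\eta}\le1 .
\end{gather*}
The \emph{scales} are the numbers $r=2^{-k}\rmax$ for $0\le k<K$. The smallest is $\rmin\le\eps_0$. Let $A_t=(1-\delta)^{-t}$ and $\alpha_t=A_{t+1}-A_t=\delta A_{t+1}$. Let $T$ be the least integer with $A_T\ge A/2$, so that $A_T\le A$.

Each edge receives a random \emph{level} $\lambda_e\in\{0,\dots,L\}$, with $\Pr[\lambda_e\ge l]=2^{-l}$ for $l\le L$. Its \emph{threshold} is $\theta_e=\frac12-\gamma\lambda_e\in[\frac38,\frac12]$.

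\paragraph{States and pressure.}
A \emph{state} $x=(p,Z)$ consists of $p\in\IR^N$ and, for each scale $r$, a real positive semidefinite $N\times N$ matrix $Z^r$. Each $Z^r$ has unit diagonal and is block diagonal, with one block for each mass. The state is \emph{nonnegative} if all entries of these matrices are. Let
\[
\phi(u)=\begin{cases}-4u,&u\le-1,\\(1-u)^2,&-1\le u\le1,\\0,&u\ge1.\end{cases}
\]
This function is convex, differentiable, nonincreasing and $4$-Lipschitz. If an edge $e=ij$ is given cost $c$, its \emph{slack} is $s_e=p_i+p_j-c$ and its \emph{pressure} is
\[
b_e(x)=\max_r\big(\phi(s_e/r)-Z^r_{ij}\big).
\]
We aim to keep $b_e\le\theta_e$, and call $e$ \emph{overloaded} otherwise. Note that
\begin{equation}\label{eq:slack}
b_e\le\theta_e\quad\Longrightarrow\quad s_e>-r/4\ \text{ for every scale }r,
\end{equation}
because $\phi(-1/4)>3/2$.

The algorithm keeps a vector $P\ge0$ of repairs. The \emph{current cost} of $e=ij$ is $c_e-P_i-P_j$. An unstored edge is given its current cost. A stored edge keeps the cost it had when it was stored, which is never smaller than its current cost.

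\paragraph{The barrier.}
For the set $H$ of stored edges, define the convex function
\begin{equation}\label{eq:barrier}
\BB(x)=\sum_r\sum_im_i(Z^r\ln Z^r)_{ii}+\Lambda\sum_{e=ij\in H}\sum_rm_e\,r\max\Big\{0,\ \phi(s_e/r)-Z^r_{ij}-\theta_e,\ -16s_e/r-4\Big\}.
\end{equation}
The first sum lies in $[0,K\Gamma\ln N]$ and vanishes when every $Z^r$ is the identity. We call the terms of the second sum \emph{penalties}. By~\eqref{eq:slack}, the penalties of $e$ vanish exactly when $b_e\le\theta_e$. The last entry of each maximum is only needed for general graphs.

Finally, let $Q_r$ be the diagonal matrix whose $i$th entry is $\exp(\ii p_i/r)$ for a left variable and $\exp(-\ii p_i/r)$ for a right variable. Put $W^r=Q_rZ^rQ_r^*$, and let $\psi_i^r(x)$ be the $i$th row of $\sqrt{W^r}=Q_r\sqrt{Z^r}Q_r^*$. These rows are unit vectors, and for every edge $ij$,
\begin{equation}\label{eq:phase}
\ip{\psi_i^r,\psi_j^r}=W^r_{ij}=Z^r_{ij}\exp\big(\ii(p_i+p_j)/r\big).
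\end{equation}

\begin{Algorithm}\label{alg}
Approximate maximum weight matching. In this section $f_t=f$ for all $t$.
\begin{enumerate}
\item Let $x_0$ have $p_0=\mathbf1$ and all $Z^r=I$. Let $g_0=0$, $P=0$ and $H=\emptyset$.
\item For $t=0,\dots,T-1$:
\begin{enumerate}
\item \textbf{Collect.} In one pass, add to $H$ every unstored edge with $b_e(x_t)\ge\theta_e-\gamma$. Call the resulting set $H_t$, and let $J_t(x)=\ip{g_t,p}+\BB(x)$.
\item \textbf{Step.} Choose $\hat p_t\ge0$ and $x_{t+1}=(p_{t+1},Z_{t+1})$, with $p_{t+1}=(1-\delta)p_t+\delta\hat p_t$, to minimize
\[
\alpha_t\delta f_t(\hat p_t)+J_t(x_{t+1}).
\]
Take a minimizer with $p_{t+1}\le2\cdot\mathbf1$. Choose $h_t\in\partial f_t(\hat p_t)$ such that $x_{t+1}$ minimizes $J_t(x)+\alpha_t\ip{h_t,p}$ over all states. Set $g_{t+1}=g_t+\alpha_th_t$.
\item \textbf{Repair.} Say that variable $i$ \emph{jumps} if $\|\psi^r_i(x_{t+1})-\psi^r_i(x_t)\|>\eta/2$ for some $r$. Increase $P_i$ by $2\rmax$ for each variable that jumps.
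\item \textbf{Drop.} Remove from $H$ every edge with $b_e(x_{t+1})<\theta_e$.
\end{enumerate}
\item Return a maximum $w$-weight matching of $E_0\cup H$.
\end{enumerate}
\end{Algorithm}

We regard $f_t$ as $+\infty$ outside $\IR^N_{\ge0}$. Lemmas~\ref{lem:stable}--\ref{lem:potential} hold for any $\Lambda>0$, with or without the Drop step. They also hold for any functions $f_t\ge f$ that are finite, convex and nondecreasing on $\IR^N_{\ge0}$ and increase at rate at most $m_i$ in coordinate $i$. We measure the $t$th step by
\[
D_t=J_t(x_{t+1})-J_t(x_t).
\]

\begin{theorem}\label{thm:bip}
On a bipartite graph, and for every choice of the levels, Algorithm~\ref{alg} returns a matching of weight at least $(1-\eps)\mu(E,w)$. Moreover, $\sum_{t<T}D_t\le84\,\delta K\Gamma\ln N$.
\end{theorem}

The first lemma is the heart of the proof. The barrier involves only stored edges, but it controls the motion of all the vectors $\psi_i^r$.

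\begin{lemma}\label{lem:stable}
Suppose that $x=(p,Z)$ minimizes $J=\ip{g,p}+\BB$ over all states. Then:
\begin{enumerate}
\item $x$ is nonnegative.
\item $g\ge0$, and each variable $i$ is incident to at most $g_i/(\Lambda m_i)$ overloaded stored edges.
\item Every state $x'$ satisfies $\sum_{r,i}m_i\|\psi_i^r(x')-\psi_i^r(x)\|^2\le16\,(J(x')-J(x))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $Z^r$ is positive definite. Otherwise, moving it toward $I$ would decrease the first sum in~\eqref{eq:barrier} at an infinite rate, while the penalties are Lipschitz.

By the subgradient optimality condition, we can replace each maximum in~\eqref{eq:barrier} by a convex combination of the entries attaining it at $x$, in such a way that $x$ still minimizes the resulting function $\tilde J$. We have $\tilde J\le J$, with equality at $x$. Let $\omega_{e,r}\ge0$ be the coefficient of $\phi(s_e/r)-Z^r_{ij}$ in $\tilde J$. The function $\tilde J$ splits as $\tilde J_1(p)+\tilde J_2(Z)$, and $x$ minimizes both parts.

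\emph{Part 1.} Stationarity in the off-diagonal entries of $Z^r$ says that
\begin{equation}\label{eq:log}
2m_i(\ln Z^r)_{ij}=\begin{cases}\omega_{e,r},&\text{if } ij=e\in H,\\0,&\text{for all other pairs } i\ne j.\end{cases}
\end{equation}
Thus $Z^r$ is the exponential of a matrix with nonnegative off-diagonal entries, and so it is entrywise nonnegative.

\emph{Part 2.} Stationarity in $p_i$ says that $g_i$ is the sum of the negated derivatives of the terms of $\tilde J$ coming from edges at $i$. Each summand is nonnegative. Suppose that $e$ is overloaded, as witnessed by scale $r$. Then the entry $0$ is not used at this scale. Also $\phi(s_e/r)>1/4$, so $s_e/r<1/2$ and $\phi'(s_e/r)\le-1$. Hence $e$ contributes at least $\Lambda m_i$ to $g_i$.

\emph{Part 3.} Let $\Delta_e$ be the change in the slack of $e$ from $x$ to $x'$. If $\omega_{e,r}>0$, then $\phi(s_e/r)\ge\max(1/4,\,-16s_e/r-4)$, which forces $|s_e/r|\le1/2$. Since $\phi$ is convex, $\phi''=2$ on $(-1,1)$, and $\nabla\tilde J_1(p)=0$,
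\begin{equation}\label{eq:J1}
\tilde J_1(p')-\tilde J_1(p)\ge\sum_{e,r}\omega_{e,r}\min\big((\Delta_e/r)^2,\ 1/4\big).
\end{equation}
Write $S_m$ for the sum of $S$ over the diagonal blocks, each multiplied by its mass. Since $Z'^r-Z^r$ has zero diagonal, \eqref{eq:log} gives
\begin{equation}\label{eq:J2}
\tilde J_2(Z')-\tilde J_2(Z)=\sum_rS_m(Z'^r\|Z^r).
\end{equation}

Now let $R=Q_r^*Q'_r$, where $Q'_r$ is the phase matrix of $x'$. The matrix $RZ^rR^*$ has the same diagonal as $Z^r$, and the same spectrum in each block. On a block we therefore have $S(RZ^rR^*\|Z^r)=\tr\big((Z^r-RZ^rR^*)\ln Z^r\big)$. Using~\eqref{eq:log} again,
\begin{equation}\label{eq:twist}
S_m(RZ^rR^*\|Z^r)=\sum_{e=ij\in H}\omega_{e,r}Z^r_{ij}\big(1-\cos(\Delta_e/r)\big)\le8\sum_e\omega_{e,r}\min\big((\Delta_e/r)^2,\ 1/4\big).
\end{equation}
On each block, unitary invariance of the Frobenius norm gives
\[
\big\|\sqrt{W'^r}-\sqrt{W^r}\big\|_F^2\le2\big\|\sqrt{Z'^r}-\sqrt{Z^r}\big\|_F^2+2\big\|R\sqrt{Z^r}R^*-\sqrt{Z^r}\big\|_F^2 .
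\]
Apply Fact~\ref{fact:hell} to both terms, multiply by the mass, and sum over blocks and scales. By \eqref{eq:J1}--\eqref{eq:twist}, the total is at most $2(\tilde J_2(Z')-\tilde J_2(Z))+16(\tilde J_1(p')-\tilde J_1(p))\le16(J(x')-J(x))$.
\end{proof}

Next, we show that the inner products~\eqref{eq:phase} determine the pressure of an edge, once its slack is known at the coarsest scale.

\begin{lemma}\label{lem:close}
Let $x,x'$ be nonnegative states, and let $e=ij$ be an edge with a fixed cost and with slacks $s,s'$ in these states. Suppose that $b_e(x)\le1/2$, that $|s-s'|\le8\eta\rmax$, and that $|W^r_{ij}-W'^r_{ij}|\le\eta$ for all $r$. Then $|b_e(x)-b_e(x')|\le513\eta<\gamma$.
\end{lemma}
\begin{proof}
Taking absolute values in~\eqref{eq:phase} gives $|Z^r_{ij}-Z'^r_{ij}|\le\eta$. Let $\rho$ be the smallest scale with $|s-s'|\le8\eta\rho$. For every scale $r\ge\rho/16$ we have $|\phi(s/r)-\phi(s'/r)|\le512\eta$. This finishes the proof if $\rho=\rmin$.

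Otherwise, consider the scale $r=\rho/2$, for which $|s-s'|/r\in(8\eta,16\eta]$. If $s\le r/8$, then $b_e(x)\le1/2$ gives $Z^r_{ij}\ge\phi(1/8)-1/2>1/4$. The angle between $W^r_{ij}$ and $W'^r_{ij}$ is then at most $\arcsin(4\eta)\le8\eta$. But this angle is $|s-s'|/r$, a contradiction. Hence $s>\rho/16$ and $s'\ge\rho/32$. So $\phi(s/r)=\phi(s'/r)=0$ at all the remaining scales $r\le\rho/32$.
\end{proof}

These two lemmas give the invariants of the algorithm.

\begin{lemma}\label{lem:inv}
Algorithm~\ref{alg} is well defined. At the start of each iteration $t$, and at the end with $t=T$:
\begin{enumerate}
\item $p_t\in[0,2]^N$, and $x_t$ minimizes $\ip{g_t,p}+\BB$. Neither Collect nor Drop changes this minimum.
\item No unstored edge is overloaded at $x_t$.
\item Each variable is incident to at most $A/\Lambda$ overloaded stored edges.
\end{enumerate}
Moreover, the final repairs satisfy $\sum_im_iP_i\le(64\delta/\eta^3)\sum_{t<T}D_t$.
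\end{lemma}
\begin{proof}
Initially every slack is at least $1$, every pressure is $0$, and the claims hold. Assume that they hold at time $t$. Collect adds nonnegative penalties that vanish at $x_t$, so $x_t$ minimizes $J_t$.

The Step has a minimizer, since $g_t\ge0$, $\BB\ge0$ and $f_t\ge f$. Any coordinate of $p_{t+1}$ above $2$ can be lowered to $2$. Indeed, this keeps $\hat p_t\ge0$, leaves the incident slacks at least $1$, and increases no term of the objective. The function $\min_ZJ_t(p,Z)$ is finite and convex in $p$, so the subgradient sum rule provides $h_t$. Dropped edges have zero penalty in a neighborhood of $x_{t+1}$, so by convexity $x_{t+1}$ remains a minimizer. This proves part 1.

Since $h_{t,i}\le m_i$, we have $g_{t+1,i}\le Am_i$. Part 3 now follows from Lemma~\ref{lem:stable}.

For part 2, dropped edges are not overloaded by definition. Consider an edge $e\notin H_t$, so that $b_e(x_t)<\theta_e-\gamma$. The Step lowers its slack by at most $4\delta=8\eta\rmax$. There are two cases.
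\begin{itemize}
\item If an endpoint jumps, then by~\eqref{eq:slack} the repaired slack is at least $\rmax$. The pressure is then at most $0$.
\item Otherwise, each $W^r_{ij}$ changes by at most $\eta$. If the slack increases, the pressure rises by at most $\eta$. If it decreases, the pressure rises by less than $\gamma$ by Lemma~\ref{lem:close}.
\end{itemize}
Finally, by Lemma~\ref{lem:stable}, the variables that jump in iteration $t$ have total mass at most $64D_t/\eta^2$. Each is repaired by $2\rmax=\delta/\eta$.
\end{proof}

The last ingredient is a potential argument in the style of Nesterov's estimate sequences~\cite{Nesterov}. Its important feature is the factor $1/\delta$ in front of the $D_t$. Define
\[
F_0=f(p_0)\le\Gamma,\qquad F_{t+1}=(1-\delta)F_t+\delta f_t(\hat p_t).
\]
By convexity, $f(p_t)\le F_t$.

\begin{lemma}\label{lem:potential}
Let $t\le T$, and let $\BB$ be the barrier just before or just after the Collect of iteration $t$ (the final barrier if $t=T$). Every state $x^\star=(p^\star,Z^\star)$ with $p^\star\ge0$ satisfies
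\[
A_tF_t+\frac1\delta\sum_{\tau<t}D_\tau\le\Gamma+\sum_{\tau<t}\alpha_\tau f_\tau(p^\star)+\BB(x^\star).
\]
\end{lemma}
\begin{proof}
Let $\Phi_\tau$ be the minimum in part 1 of Lemma~\ref{lem:inv}, so $\Phi_0=0$. By the choice of $h_\tau$,
\[
\Phi_{\tau+1}=\Phi_\tau+D_\tau+\alpha_\tau\ip{h_\tau,p_{\tau+1}}\qquad\text{and}\qquad\Phi_{\tau+1}\le\Phi_\tau+\alpha_\tau\ip{h_\tau,p_\tau}.
\]
Hence $D_\tau\le\alpha_\tau\ip{h_\tau,p_\tau-p_{\tau+1}}$. Since $p_{\tau+1}-\hat p_\tau=\frac{1-\delta}{\delta}(p_\tau-p_{\tau+1})$, we obtain
\[
\Phi_{\tau+1}-\Phi_\tau\ \ge\ \frac{D_\tau}{\delta}+\alpha_\tau\ip{h_\tau,\hat p_\tau}\ \ge\ \frac{D_\tau}{\delta}+\alpha_\tau\big(f_\tau(\hat p_\tau)-f_\tau(p^\star)+\ip{h_\tau,p^\star}\big).
\]
Sum over $\tau<t$, and use
\[
\sum_{\tau<t}\alpha_\tau f_\tau(\hat p_\tau)=A_tF_t-F_0,\qquad\sum_{\tau<t}\alpha_\tau h_\tau=g_t,\qquad\Phi_t\le\ip{g_t,p^\star}+\BB(x^\star).\qedhere
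\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Since $\Lambda=2A$, Lemma~\ref{lem:inv} shows that no edge is ever overloaded. By~\eqref{eq:slack}, the vector $p_T+P+\rmin\mathbf1$ satisfies all the constraints $p_i+p_j\ge c_e$. Therefore
\begin{equation}\label{eq:lower}
\mu(E,w')\le F_T+\eps_0\Gamma+\sum_im_iP_i\le F_T+\eps_0\Gamma+\frac1{2\delta A_T}\sum_{t<T}D_t ,
\end{equation}
where we used $64\delta/\eta^3=1/(2\delta A)$.

Let $H$ be the final stored set, and let $y$ be an optimal fractional vertex cover of $(H,w')$. Set $p^\star_i=\min(1,y_v/m_i)$ for each variable $i$ of $v$, and let each block of each $Z^{\star r}$ be the all-ones matrix. Every stored edge has nonnegative slack at $x^\star$, and hence zero penalty. So
\begin{equation}\label{eq:comp}
f(p^\star)\le\mu(H,w'),\qquad\BB(x^\star)\le K\Gamma\ln N .
\end{equation}
Both $\Gamma$ and $K\Gamma\ln N$ are at most $\eps_0A_T\Gamma$. Thus Lemma~\ref{lem:potential} gives, with room to spare,
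\begin{equation}\label{eq:upper}
A_TF_T+\frac1\delta\sum_{t<T}D_t\le A_T\big(\mu(H,w')+20\eps_0\Gamma\big).
\end{equation}
Combining \eqref{eq:lower} and~\eqref{eq:upper},
\[
A_T\big(\mu(E,w')-\mu(H,w')\big)+\frac1{2\delta}\sum_{t<T}D_t\le21\eps_0A_T\Gamma .
\]
Both terms on the left are nonnegative, so the bound on $\sum_tD_t$ follows. By Lemma~\ref{lem:balance}, the output weighs at least $\mu(E,w)-21\eps_0\Gamma=\mu(E,w)-\eps\nu/2\ge(1-\eps)\mu(E,w)$.
\end{proof}

\subsection*{Semi-Streaming Implementation}

Each iteration takes one pass, and $T=O(\delta^{-1}\ln A)$. Since $1/\eps_0=O(\log^2(n)/\eps)$ and $K+\ln A=O(\log(\log(n)/\eps))$, this is the pass bound of Result~\ref{res:bip}.

We store $p_t$, $g_t$, $P$, the set $H$ with its costs, and the matrices $\ln Z^r$, which are sparse by~\eqref{eq:log}. The levels come from a $k$-wise independent hash function, for a suitably large even $k=\Ot(n)$ with $k\ge n$. It remains to bound $|H_t|$. The following lemma says that few edges can be near their thresholds unless many exceed them.

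\begin{lemma}\label{lem:sample}
Fix a family of at most $2^{k/2}$ vectors $\beta\in[-\infty,\infty]^E$, independently of the levels. With probability at least $1-16\cdot2^{-k/2}$, every member of the family satisfies
\[
|\{e:\beta_e\ge\theta_e-2\gamma\}|\le24\,|\{e:\beta_e>\theta_e\}|+O(k).
\]
\end{lemma}
\begin{proof}
Fix $\beta$, and let $Y$ and $X$ be the sizes of the sets on the left and on the right. An edge is counted by $Y$ exactly when $\lambda_e\ge l_e$, for some $l_e\in\{0,1,\dots,\infty\}$ determined by $\beta_e$. It is counted by $X$ whenever $\lambda_e\ge l_e+3$. Edges with $l_e+3>L$ are counted by $Y$ with probability at most $4/n^2$. Hence $\Ex Y\le8\,\Ex X+2$. Apply Fact~\ref{fact:tail} to $X$ and $Y$, and take a union bound.
\end{proof}

A stored edge keeps its old cost, so it may be far from its threshold under its current cost. We therefore apply the lemma to a short description of the entire run.

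\begin{lemma}\label{lem:space}
With probability $1-e^{-\Omega(n)}$, we have $|H_t|=\Ot(n)$ for all $t$.
\end{lemma}
\begin{proof}
Fix $t$. The \emph{birth} of $e\in H_t$ is the last iteration $\tau\le t$ in which it was collected. Since $e$ is never overloaded and has not been dropped since then, it has pressure exactly $\theta_e$ at each of $x_{\tau+1},\dots,x_t$. Put $d=\lceil\log_2N\rceil$ and $\sigma=\eta/(2d)$.

\emph{The description.} By Lemma~\ref{lem:stable} and Theorem~\ref{thm:bip},
\begin{equation}\label{eq:energy}
\sum_{\tau<T}\sum_{r,i}\|\psi_i^r(x_{\tau+1})-\psi_i^r(x_\tau)\|^2=\Ot(\delta\Gamma/\mmin)=\Ot(\delta n).
\end{equation}
We record $t$ and three further items.
\begin{enumerate}
\item The list of all jumps with their times. It has length $\Ot(n)$ by~\eqref{eq:energy}, and it determines the current cost of every edge at every time.
\item All entries $W^r_{ij}$ at all times, up to error $\sigma$. By~\eqref{eq:energy}, Cauchy--Schwarz and $T=\Ot(1/\delta)$, the vectors $\psi_i^r$ travel a total distance of $\Ot(n)$. Take a new snapshot of $\psi_i^r$ whenever it is more than $\sigma/4$ away from its last snapshot. This gives $\Ot(n)$ snapshots. Record their times, and encode them by Fact~\ref{fact:jl} with error $\sigma/2$.
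\item A greedy spanner~\cite{ADDJS} of $H_t$, viewed as a graph on the variables. Scan the edges in order of birth, and keep an edge unless the kept edges already join its endpoints by a path of length at most $2d$. The kept graph has girth greater than $2d$, so it has $O(N)$ edges. For each kept edge $ij$, record its name, birth and level, and the value of $p_i+p_j$ at its birth up to error $\sigma\rmax$.
\end{enumerate}
This takes $\Ot(n)$ bits for every choice of the levels. We choose $k$ to be at least twice this bound.

\emph{The vector $\beta$.} Call a nonnegative state $x'$ \emph{consistent at time $\tau$} if the following hold:
\begin{itemize}
\item its entries $W'^r_{ij}$ are within $\sigma$ of those recorded for time $\tau$;
\item each kept edge born before $\tau$ has pressure equal to its threshold, under its stored cost;
\item each kept edge $ij$ born at $\tau$ has $p'_i+p'_j$ within $\sigma\rmax$ of the recorded value.
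\end{itemize}
The true state $x_\tau$ is consistent at time $\tau$. Define
\[
\beta_e=\max_{\tau\le t}\ \inf\{b_e(x'):x'\text{ is consistent at time }\tau\},
\]
where $e$ is given its current cost at the start of iteration $\tau$. For the fixed input graph, $\beta$ depends only on the description. No edge is ever overloaded, and lowering a cost cannot raise the pressure. So $\beta_e\le\theta_e$ for every edge.

\emph{Stored edges have large $\beta_e$.} Let $e\in H_t$ be born at $\tau$, and let $x'$ be consistent at time $\tau$. The entries of $W$, and hence those of $Z$, differ by at most $2\sigma$ between $x_\tau$ and $x'$.

We claim that the slack of each kept edge born at or before $\tau$ differs by at most $2\sigma\rmax$. For edges born at $\tau$ this is immediate. An older edge has pressure equal to its threshold in both states. Consider the state in which its slack is larger, and a scale $r$ attaining its pressure there. At this scale $\phi\ge1/4$, so $\phi'\le-1$ at this slack and at all smaller slacks. A difference of more than $2\sigma r$ would therefore overload the edge in the other state. This proves the claim.

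The endpoints of $e=ij$ are joined by a path of at most $2d$ kept edges born at or before $\tau$. This path alternates between left and right variables, so $p_i+p_j$ is the alternating sum of the corresponding quantities along it. Thus the slack of $e$ differs by at most $4d\sigma\rmax=2\eta\rmax$ between $x_\tau$ and $x'$. By Lemma~\ref{lem:close}, $b_e(x')\ge b_e(x_\tau)-\gamma\ge\theta_e-2\gamma$.

Hence $\beta_e\ge\theta_e-2\gamma$ for all $e\in H_t$, and Lemma~\ref{lem:sample} gives $|H_t|=O(k)$.
\end{proof}

The algorithm aborts if it exceeds this bound. Theorem~\ref{thm:bip} and Lemma~\ref{lem:space} now give Result~\ref{res:bip}.

\section{Maximum Weight General Matching}\label{sec:gen}

To prove Result~\ref{res:gen}, we let the stored edges be covered by odd sets. We also make the penalties weak enough that edges inside small odd sets can ignore them. The recent $O(1/\eps^2)$-pass algorithms~\cite{Terao,Chen} also exploit the fact that small odd sets contain few edges.

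\begin{Algorithm}\label{alg:gen}
Run Algorithm~\ref{alg} with three changes.
\begin{enumerate}
\item Omit the Drop step.
\item Set $\Lambda=\eps_0^2A/(2K)$.
\item Let $f_t(p)$ be the minimum value of an odd-set cover $(y,z)$ of $(H_t,w')$ such that $y_v\ge m_ip_i$ for every variable $i$ of every vertex $v$.
\end{enumerate}
\end{Algorithm}

The functions $f_t$ meet the requirements listed after Algorithm~\ref{alg}, so Lemmas~\ref{lem:stable}--\ref{lem:potential} apply.

\begin{theorem}\label{thm:gen}
On any graph, and for every choice of the levels, Algorithm~\ref{alg:gen} returns a matching of weight at least $(1-\eps)\mu(E,w)$.
\end{theorem}
\begin{proof}
It suffices to establish \eqref{eq:lower} and~\eqref{eq:upper}, since the rest of the proof of Theorem~\ref{thm:bip} is unchanged.

\emph{Proof of~\eqref{eq:lower}.} Start from $y^0_v=U_v$ and $z^0=0$. Let $(y^{t+1},z^{t+1})$ be $(1-\delta)(y^t,z^t)$ plus $\delta$ times a cover attaining $f_t(\hat p_t)$. Then $(y^t,z^t)$ has value $F_t$, and $y^t_v\ge m_ip_{t,i}$ for every variable $i$ of $v$.

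Consider an edge $e=ij$. Let $\tau$ be the iteration in which it is stored, or $\tau=T$ if it never is. By Lemma~\ref{lem:inv} and~\eqref{eq:slack}, the pair $(y^\tau,z^\tau)$ covers $e$ up to a deficit of $m_e(P_i+P_j+\rmin)$, where $P$ is the final repair vector. Every cover averaged in from iteration $\tau$ onward covers $e$ fully, so the same bound holds for $(y^T,z^T)$. Now add $m_i(P_i+\rmin)$ to $y^T_v$ for each variable $i$ of each vertex $v$. The result is an odd-set cover of $(E,w')$, which proves~\eqref{eq:lower}.

\emph{Proof of~\eqref{eq:upper}.} Let $H$ be the final stored set, and take an optimal laminar cover $(y,z)$ of $(H,w')$. For each set with $|S|>1/\eps_0$, add $z_S/2$ to $y_v$ for all $v\in S$ and reset $z_S$ to zero. This preserves feasibility and multiplies the value by at most $1+2\eps_0$.

Define $x^\star$ from $y$ as in the proof of Theorem~\ref{thm:bip}. Since $H_t\subseteq H$, we have $f_t(p^\star)\le\mu(H,w')+2\eps_0\Gamma$ for all $t$.

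A stored edge has nonnegative slack at $x^\star$, and so no penalty, unless it lies inside a remaining odd set. By laminarity, each vertex has fewer than $1/\eps_0$ such edges, so their total mass is at most $\Gamma/\eps_0$. Each has slack at least $-1$, and thus penalty at most $16\Lambda m_e$ per scale. Therefore
\[
\BB(x^\star)\le K\Gamma\ln N+16K\Lambda\Gamma/\eps_0\le17\eps_0A_T\Gamma .
\]
Lemma~\ref{lem:potential} now yields~\eqref{eq:upper}.
\end{proof}

\subsection*{Semi-Streaming Implementation}

The number of passes is the same as before. For the space, it is enough to describe one state at a time.

\begin{lemma}\label{lem:space-gen}
With probability $1-e^{-\Omega(n)}$, Algorithm~\ref{alg:gen} stores $\Ot(n/\eps^{5/2})$ edges.
\end{lemma}
\begin{proof}
At the start of iteration $t$, record $P$, the vector $p_t$ up to error $\eta\rmin$, and the entries of each $Z^r_t$ up to error $\eta$. By Fact~\ref{fact:jl} this takes $\Ot(n)$ bits. It determines the pressure of every edge, under its current cost, up to error $9\eta$. Let $\beta_e$ be this estimate minus $\gamma/2$.

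Every edge collected in iteration $t$ has $\beta_e\ge\theta_e-2\gamma$. Every edge with $\beta_e>\theta_e$ is overloaded, and by Lemma~\ref{lem:inv} there are at most $NA/\Lambda=\Ot(n/\eps^2)$ such edges. By Lemma~\ref{lem:sample}, each of the $\Ot(1/\sqrt\eps)$ iterations collects $\Ot(n/\eps^2)$ edges.
\end{proof}

Result~\ref{res:gen} follows from Theorem~\ref{thm:gen} and Lemma~\ref{lem:space-gen}.

\section{Further Extensions and Discussions}\label{sec:ext}

\subsection{Exact Weighted Bipartite Matching}

With steps of length about $1/\sqrt n$, we can avoid repairs entirely. The number of passes then depends only logarithmically on the accuracy.

\begin{corollary}\label{cor:weighted}
A maximum weight bipartite matching can be found in $O(\sqrt n\log^4n)$ passes and $\Ot(n)$ space, with probability $1-e^{-\Omega(n)}$.
\end{corollary}
\begin{proof}
Run Algorithm~\ref{alg} with
\[
\eps_0=\frac1{4\Gamma},\qquad\delta^2=\frac{\mmin\eta^2}{128\,\Gamma'},\qquad\text{where }\Gamma'=2K\Gamma\ln N .
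\]
The other parameters are defined from these as before. Then $T=O(\sqrt n\log^4n)$. Let $\mu_t=\max_{\tau\le t}\mu(H_\tau,w')$, keep a matching that attains it, and use $f_t=\max(f,\mu_t)$.

Apply Lemma~\ref{lem:potential} at time $t$, with the state $x^\star$ of~\eqref{eq:comp} for the stored set $H_t$. This gives $F_t\le\mu_t+\Gamma'/A_t$, and so $f_t(p_t)\le\mu_t+\Gamma'/A_t$. Staying at $x_t$ is a feasible choice in the Step, and $f_t(\hat p_t)\ge\mu_t$. Hence
\[
D_t\le\alpha_t\delta\big(f_t(p_t)-f_t(\hat p_t)\big)\le2\delta^2\Gamma'=\mmin\eta^2/64 .
\]
By Lemma~\ref{lem:stable}, no variable jumps, so $P=0$ throughout.

Every edge therefore always has its original cost. No edge is overloaded, and every edge of $H_t$ has pressure at least $\theta_e-\gamma$ at $x_t$. The description in the proof of Lemma~\ref{lem:space-gen} then gives $|H_t|=\Ot(n)$.

Finally, the first inequality of~\eqref{eq:lower} and Lemma~\ref{lem:potential} at time $T$ give
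\[
\mu(E,w')\le F_T+\eps_0\Gamma\le\mu_{T-1}+3\eps_0\Gamma<\mu_{T-1}+1 .
\]
By Lemma~\ref{lem:balance} and the integrality of $w$, the kept matching together with $E_0$ contains a maximum weight matching of $G$.
\end{proof}

\subsection{Exact Cardinality Bipartite Matching}

As in~\cite{AJJST}, we can complete an approximate matching by augmenting paths. We use the theorem of Hoppenworth, Li, Mahabadi and Tarnawski~\cite{HLMT}: exact single-source distances in a digraph with nonnegative, polynomially bounded integer lengths can be computed with high probability in $\Ot(n)$ space and $n^{1/3+o(1)}$ passes.

\begin{corollary}\label{cor:card}
A maximum cardinality bipartite matching can be found with high probability in $n^{4/9+o(1)}$ passes and $\Ot(n)$ space.
\end{corollary}
\begin{proof}
Result~\ref{res:bip} with $\eps=n^{-8/9}$ takes $\Ot(n^{4/9})$ passes and leaves at most $n^{1/9}$ augmentations. For each one, orient the arriving edges according to the current matching, and compute distances from the unmatched vertices of one side. One more pass finds parent pointers, and hence an augmenting path. In total the augmentations take $n^{1/9+1/3+o(1)}$ passes.
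\end{proof}

\subsection{Precision and Working Space}\label{sec:precision}

We now explain how to compute with $O(\log n)$-bit numbers within the stated space. All parameters, and their reciprocals, are bounded by fixed polynomials in $n$. Choose inverse polynomials $\xi\ll\zeta$ that are sufficiently small in comparison, and a grid whose spacing is a still smaller inverse polynomial.

\paragraph{Finite states.}
In a \emph{finite state}, $p\in[0,2]^N$ lies on the grid, and each $Z^r$ is $\exp(X^r)$ rescaled to have unit diagonal. Here $X^r$ is a symmetric grid matrix with polynomially bounded entries, nonnegative off the diagonal and supported on the diagonal and $H$. We also require the diagonal of $\exp(X^r)$ to lie in $[1/2,2]$.

Every exact minimizer with $p\in[0,2]^N$ is approximated by a finite state. To see this, note that by~\eqref{eq:log} the off-diagonal entries of $\ln Z^r$ lie in $[0,\Lambda]$, and that its eigenvalues are at most $\ln N$. If a diagonal entry were $-u$ with $u>0$, the eigenvector equation would give $1=Z^r_{ii}\le e^{-u/2}+4N^3\Lambda^2/u^2$. So $u$ is polynomially bounded too.

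The entries of $Z^r$, $\sqrt{Z^r}$ and $Z^r\ln Z^r$ can be recomputed on demand, to inverse polynomial accuracy, in polylogarithmic space. This uses polynomial approximation and the fact that iterated matrix multiplication is in $\mathsf{NC}$. We never write these dense matrices down.

\paragraph{The Step.}
Enumerate finite states $x_{t+1}$ with $\hat p_t\ge0$, together with grid vectors $g_{t+1}\ge0$ for which $h_{t,i}\le m_i$. Accept a pair if all of the following hold:
\begin{itemize}
\item up to error $\xi$, it minimizes the Step objective, and $x_{t+1}$ minimizes $\ip{g_{t+1},p}+\BB$ over $p\in[0,2]^N$;
\item up to error $\xi$, the vector $h_t$ satisfies the subgradient inequality on $[0,2]^N$;
\item each variable has at most $A/\Lambda$ stored edges with pressure above $\theta_e+\zeta$.
\end{itemize}
Rounding the exact Step gives such a pair. The conditions can be tested by further enumeration in $\Ot(n+|H|)$ space, evaluating $f_t$ through laminar covers in Section~\ref{sec:gen}. We drop an edge only when its pressure is below $\theta_e-\zeta$. By convexity, this leaves $x_{t+1}$ optimal up to an error $\xi'=\poly(n)\,\xi/\zeta$.

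\paragraph{The analysis.}
Each Step restores near-optimality, so errors are not amplified from one iteration to the next. Lemma~\ref{lem:potential} acquires an additive error of $\poly(n)\,\xi'$. Parts 1 and 3 of Lemma~\ref{lem:stable} remain valid for an exact minimizer over $p\in[0,2]^N$. Comparing both $x_t$ and $x_{t+1}$ with that minimizer replaces the bound $16D_t$ by $32(D_t+2\xi')$, which is absorbed by halving $\delta$ and adjusting constants. All comparisons with thresholds, including the equalities in Lemma~\ref{lem:space}, now have tolerance $O(\zeta)$. This is absorbed by the gap between $513\eta$ and $\gamma$, after subtracting $O(\zeta)$ from $\beta$.

\section{Concluding Remarks and Open Questions}

We have shown that, up to factors polylogarithmic in $n$, the pass complexity of approximate matching is at most $1/\sqrt\eps$. We do not know whether this is optimal.

\begin{quote}
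\textbf{Open question 1:} \emph{Do $\poly(\log n,\log(1/\eps))$ passes suffice, or is a polynomial dependence on $1/\eps$ necessary?}
\end{quote}

Logarithmic factors enter our analysis through both the entropy and the random thresholds. As a result, the question of~\cite{Assadi} remains open for larger $\eps$.

\begin{quote}
\textbf{Open question 2:} \emph{Can $O(1/\eps)$ passes be achieved with no dependence on $n$?}
\end{quote}

On general graphs, our treatment of odd sets costs a polynomial in $1/\eps$ in space. Removing this cost would give an exact semi-streaming algorithm for general cardinality matching in $\Ot(\sqrt n)$ passes.

\begin{quote}
\textbf{Open question 3:} \emph{Does Result~\ref{res:gen} hold in $\Ot(n)$ space?}
\end{quote}

\end{document}
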